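# Time-uniform two-sided estimates for the absorbed kinetic Fokker–Planck kernel in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathrm p^D_t(x,y)$ be the transition density of the underdamped Langevin process killed when its position leaves a bounded domain of $\mathbb R^d$. We prove that
$$\mathrm p^D_t(x,y)=t^{-2d}H_t(x)H_t(y)\exp\Big(-I_t(x,y)+O\big(1+I_t(x,y)^{2/3}\big)\Big),$$
uniformly in $t\in(0,1]$ and in all positions and velocities. Here $I_t$ is the least action of a path confined to the domain, and $H_t$ is an explicit boundary factor involving the curvature. The estimate holds in every domain of finite type, convex or not, and in every $C^2$ domain with an additional squared-logarithmic error in the exponent. We deduce the exact cubic-exponential decay of the quasi-stationary density. We also compare $\mathrm p^D_t$ with the product of the principal eigenvectors, with constants of the optimal order $\mathrm e^{\pm C/t^3}$.

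## 1. Introduction

The underdamped Langevin process is the solution in $\mathbb R^d\times\mathbb R^d$ of
$$\mathrm dq_t=p_t\,\mathrm dt,\qquad \mathrm dp_t=F(q_t)\,\mathrm dt-\gamma p_t\,\mathrm dt+\sigma\,\mathrm dB_t. \tag{1.1}$$
We kill it at the first time $\tau_\partial$ at which $q_t$ leaves a bounded domain $\mathcal O$. Its transition density $\mathrm p^D_t$ on $D=\mathcal O\times\mathbb R^d$ is the Dirichlet heat kernel of the kinetic Fokker–Planck equation. The aim of this work is to determine its size for all times, positions and velocities.

For the Laplacian in a bounded $C^{1,1}$ domain, the answer is due to Davies [3] and Zhang [20]. For $t\le1$, the kernel is bounded above and below by Gaussian functions multiplied by a factor $1\wedge\operatorname{dist}(\cdot,\partial\mathcal O)/\sqrt t$ at each endpoint. Estimates with the exact constant in the exponential were later obtained for balls [14] and convex domains [17].

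Less is known for (1.1). Lelièvre, Ramil and Reygner [11] proved a Gaussian upper-bound that does not see the boundary. Ramil [15] treated $\mathcal O=(0,1)$ and showed that, for each fixed $t$, the density is comparable to an explicit function of $x$ times an explicit function of $y$. The dependence of the constants on $t$ is not quantified there. In higher dimension, [15] reduces such a product estimate to an estimate on the survival probability, which is left open.

Henderson, Lucertini and Wang [6] obtained upper-bounds with the right boundary decay and time scaling in a half-space, and they raised the question of non-convex domains. Local regularity at the boundary was studied in [7, 18, 21, 9]. Kim and Weidner [10] recently proved a Hopf lemma and boundary Harnack estimates near the grazing set. These are local, and they exclude the layer where solutions are exponentially small. To our knowledge, no two-sided Gaussian estimate uniform in time was available, even on a half-line.

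We prove such an estimate in every dimension. It differs from the elliptic one in two ways.

- The exponential term is governed by an obstacle problem for the action $\frac1{2\sigma^2}\int|f''+\gamma f'|^2$. The value of this problem accounts for the Gaussian decay, for the vanishing to infinite order at outgoing boundary points, and for the decay at large velocities.
- The boundary factor depends on the curvature. A fast particle grazing a concave part of the boundary is carried away from it after a time of order $|p|^{-4}$, which can be much shorter than $t$.

The proof works on path space. Near each endpoint there may be a long range of time scales on which the boundary looks flat. We show that this range carries almost no action, and that it produces the boundary factor through the persistence exponent $1/4$ of the integrated Brownian process. Outside this range, a path of action $I$ can approach the boundary on only $O(1+I^{1/3})$ time blocks. On these blocks, a finite-dimensional Gaussian computation gives the exact exponential rate.

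Several tools come from earlier work. Cameron–Martin shifts were used to move the barrier in persistence problems in [2]. Pushing an almost admissible path inward is a classical device in state-constrained control [19]. The symmetrization in Section 3.5 is the usual proof of the shifted small-ball inequality, see [13]. The splitting of time into three parts in Section 4.3 is as in [15].

**Notations.** We write $x=(q,p)$, $y=(q',p')$ and $x^*=(q,-p)$. The *state* of a path $f$ at time $s$ is $(f(s),f'(s))$. The positive constants $c,C$ may change from line to line. They depend only on the domain, its defining function and the coefficients of (1.1). We write $u\asymp v$ if $cv\le u\le Cv$.

## 2. Main results

### 2.1 Model

Let $d\ge1$, $F\in C^\infty(\mathbb R^d,\mathbb R^d)$, $\gamma\in\mathbb R$ and $\sigma>0$. Let $\mathcal O$ be a bounded connected open set of class $C^2$. Fix $\rho\in C^2(\mathbb R^d)$, constant outside a ball, such that $\mathcal O=\{\rho>0\}$, $\partial\mathcal O=\{\rho=0\}$ and $\nabla\rho\ne0$ on $\partial\mathcal O$. Whenever the derivative exists, set
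$$\rho_j(x)=\frac1{j!}(p\cdot\nabla)^j\rho(q),\qquad j\ge0.$$

We say that $\mathcal O$ is of *finite type* if there is $m\ge2$ such that $\rho\in C^{m+1}$ and $\rho_1(x),\dots,\rho_m(x)$ never vanish together when $q\in\partial\mathcal O$ and $p\neq0$. Intervals are of finite type, and so are $C^3$ domains with definite second fundamental form. So is every bounded domain with real-analytic boundary: a line tangent to infinite order would lie entirely in $\partial\mathcal O$, and compactness then gives a uniform $m$.

We use three known results.

1. The density $\mathrm p^D$ exists and is positive and continuous on $\mathbb R_+^*\times D\times D$ [11, Theorem 2.20].
2. There are $\lambda_0>0$ and positive, bounded, continuous, integrable functions $\phi,\psi$ on $D$ such that
$$\int_D\mathrm p^D_t(x,y)\phi(y)\,\mathrm dy=\mathrm e^{-\lambda_0t}\phi(x),\qquad\int_D\psi(x)\mathrm p^D_t(x,y)\,\mathrm dx=\mathrm e^{-\lambda_0t}\psi(y),$$
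see [12, Theorem 2.13]. We normalize them by $\int\psi=\int\phi\psi=1$, so that $\psi$ is the quasi-stationary density.
3. For a real Brownian process $B^1$, the probability that $1+s+\int_0^sB^1>0$ for all $s\le u$ is asymptotic to a positive constant times $u^{-1/4}$ as $u\to\infty$ [8, 5]. By scaling, uniformly in $\alpha,u>0$,
$$\mathbb P\Big(\alpha^{3/2}+\alpha^{1/2}s+\int_0^sB^1\ge0\ \text{ for all }s\le u\Big)\asymp1\wedge(\alpha/u)^{1/4}. \tag{2.1}$$

### 2.2 Two-sided estimates

For $x,y\in D$, call $f\in H^2([0,t],\mathbb R^d)$ *admissible* if it has state $x$ at time $0$, has state $y$ at time $t$, and stays in $\overline{\mathcal O}$. Define
$$I_t(x,y)=\inf_{f\text{ admissible}}\frac1{2\sigma^2}\int_0^t|f''+\gamma f'|^2\,\mathrm ds<\infty.$$

**Theorem 2.1 (Absorbed transition density).** *There exists $C>0$ such that, for all $t\in(0,1]$ and $x,y\in D$,*
$$\left|\log\frac{t^{2d}\,\mathrm p^D_t(x,y)}{H_t(x)H_t(y)}+I_t(x,y)\right|\le C\big(1+I_t(x,y)^{2/3}+L^2\big) \tag{2.2}$$
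*in each of the following two cases.*

*(i) The domain is of finite type, $L=0$, and*
$$H_t(x)=1\wedge\Big[\big(\rho_0(x)^{1/6}+|\rho_1(x)|^{1/2}\big)\Big(t^{-1/4}+\sum_{j=2}^m|\rho_j(x)|^{\frac1{4j-6}}\Big)\Big].$$

*(ii) The domain is only assumed to be $C^2$, $L=\log(2+t|p|^4+t|p'|^4)$, and*
$$H_t(x)=1\wedge\big[\big(\rho_0(x)^{1/6}+|\rho_1(x)|^{1/2}\big)t^{-1/4}\big].$$

**Remark 2.2 (Gaussian form).** In case (i), $\mathrm p^D_t(x,y)\asymp t^{-2d}H_t(x)H_t(y)$ wherever $I_t(x,y)\le1$. Moreover, for every $\varepsilon>0$ and all $t,x,y$ as above,
$$c_\varepsilon\,\mathrm e^{-(1+\varepsilon)I_t(x,y)}\le\frac{t^{2d}\,\mathrm p^D_t(x,y)}{H_t(x)H_t(y)}\le C_\varepsilon\,\mathrm e^{-(1-\varepsilon)I_t(x,y)}.$$
We do not claim that the exponent $2/3$ in (2.2) is optimal.

**Remark 2.3 (Scaling limits).** Rescaling time in case (ii) gives a Varadhan formula. For $q,q'\in\mathcal O$ and $v,v'\in\mathbb R^d$, the quantity $-t^3\log\mathrm p^D_t((q,v/t),(q',v'/t))$ converges as $t\to0$ to $I_1((q,v),(q',v'))$ computed with $\gamma=0$. Also, when $F=0$ and $\gamma=0$, dilating an interval shows that case (i) holds on the half-line, with $\rho(q)=q$, for all $t>0$.

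Let $I_t(x)$ be the infimum defining $I_t(x,y)$, taken without the condition at time $t$.

**Corollary 2.4 (First exit time probability).** *In case (i), for all $t\in(0,1]$ and $x\in D$,*
$$\left|\log\frac{\mathbb P_x(\tau_\partial>t)}{H_t(x)}+I_t(x)\right|\le C\big(1+I_t(x)^{2/3}\big).$$

### 2.3 Eigenvectors and long-time asymptotics

The next two results hold in every $C^2$ domain. Set $H=1\wedge(\rho_0^{1/6}+|\rho_1|^{1/2})$ and define the braking cost
$$V(x)=\inf\Big\{\frac1{2\sigma^2}\int_0^\infty|f''|^2\,\mathrm ds:\ (f(0),f'(0))=x,\ f(\mathbb R_+)\subset\overline{\mathcal O}\Big\}.$$
It is positively homogeneous of degree $3$ in $p$.

**Theorem 2.5 (Eigenvector estimates).** *For all $x\in D$,*
$$\Big|\log\frac{\phi(x)}{H(x)}+V(x)\Big|+\Big|\log\frac{\psi(x^*)}{H(x)}+V(x)\Big|\le C\big(1+V(x)^{2/3}\big).$$

For $\mathcal O=(0,1)$ and $p<0$, one has $V(x)=2|p|^3/(9\sigma^2q)$. This is the leading exponent in [15], where the one-dimensional eigenvectors are described more finely, up to multiplicative constants.

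**Theorem 2.6 (Product estimate and long-time asymptotics).** *Let*
$$\mathrm r_t(x,y)=\frac{\mathrm e^{\lambda_0t}\,\mathrm p^D_t(x,y)}{\phi(x)\psi(y)}.$$
*There is $\alpha>0$ such that, on $D\times D$,*
$$\mathrm e^{-C/t^3}\le \mathrm r_t\le\mathrm e^{C/t^3}\quad(0<t\le1),\qquad|\mathrm r_t-1|\le C\mathrm e^{-\alpha t}\quad(t\ge1).$$
*The order $t^{-3}$ is optimal: $\sup\mathrm r_t\ge\mathrm e^{c/t^3}$ and $\inf\mathrm r_t\le\mathrm e^{-c/t^3}$ for small $t$.*

The first estimate is a quantitative form of intrinsic ultracontractivity [4]. Integrating the second shows that the law conditioned on survival converges exponentially fast to $\psi(y)\,\mathrm dy$ in total variation, uniformly in the initial law.

Section 3 proves the upper and lower bounds for the process without force. Section 4 restores the force and proves the results above. Dividing $q$ and $p$ by $\sigma$, we assume from now on that $\sigma=1$.

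## 3. Estimates for the process without force

Fix $t\in(0,1]$ and $x,y\in D$, and write $I=I_t(x,y)$. We treat cases (i) and (ii) together.

Let $\mathbf M$ be the law of the position path of (1.1) with $F=0$, conditioned to go from $x$ to $y$ in time $t$, multiplied by the unkilled transition density. An explicit formula is given in (3.6). Let $S$ be the set of paths staying in $\mathcal O$, and put
$$W_f(s)=f'(s)-p+\gamma(f(s)-q),\qquad\omega(f)=\sup_{[0,t]}|W_f|.$$
For $E\ge0$, define
$$N=N(E)=\big\lceil K\big((1+I+E)^{1/3}+L\big)\big\rceil,\qquad h=t/N. \tag{3.1}$$
Here $K$ is a sufficiently large constant, independent of $t,x,y,E$. **In this section, $c$ and $C$ do not depend on $K$.** Note that $1+I+E\le N^3$.

**Proposition 3.1 (Upper-bound).** *There are sets of paths $(\mathcal G_E)_{E\ge0}$, with $\mathcal G_0=\emptyset$, such that:*

*(a) $\mathbf M(S\setminus\mathcal G_E)\le t^{-2d}H_t(x)H_t(y)\,\mathrm e^{-E+CN(E)^2}$;*

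*(b) if $f\in S\cap\mathcal G_E$, then $\omega(f)\le CN(E)$ and $I\le E+CN(E)^2$.*

**Proposition 3.2 (Lower-bound).** *One has $\mathbf M(S)\ge t^{-2d}H_t(x)H_t(y)\,\mathrm e^{-I-CN(0)^2}$.*

### 3.1 Splines and bridges

Put $\mathcal Af=f''+\gamma f'$, $\|f\|=\|\mathcal Af\|_{L^2}$ and $\mathcal E(f)=\|f\|^2/2$. Let $s_\gamma=\int_0^s\mathrm e^{-\gamma r}\mathrm dr$, so that $s_\gamma\asymp s$ on $[0,1]$. The *free flight* $\ell(s)=q+s_\gamma p$ starts from $x$ and satisfies $\mathcal A\ell=0$.

If $k(0)=k'(0)=0$, then $k'(s)=\int_0^s\mathrm e^{-\gamma(s-r)}\mathcal Ak(r)\,\mathrm dr$. The Cauchy–Schwarz and Hardy inequalities give
$$|k(s)|+s|k'(s)|\le C\|k\|s^{3/2},\qquad\|k/s^2\|_{L^2}+\|k'/s\|_{L^2}\le C\|k\|. \tag{3.2}$$

Suppose that the range of $f\in H^2([0,t])$ has diameter at most $C$. Applying (3.2) forward or backward from time $s$ gives $cu|f'(s)|\le C+C\|f\|u^{3/2}$ for $u\le t/2$. The choice $u=(t/2)\wedge\mathcal E(f)^{-1/3}$ yields
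$$\sup|f'|\le C\big(t^{-1}+\mathcal E(f)^{1/3}\big). \tag{3.3}$$
In particular $h\sup|f'|\le C/K$ if $\mathcal E(f)\le1+I+E$. Taking an almost optimal admissible path, we get $h(|p|+|p'|)\le C/K$.

A *spline* on $[a,b]$ is a path minimizing $\mathcal E$ for its given end states. Equivalently, it is orthogonal to $H^2_0([a,b])$ for the inner product of $\|\cdot\|$, which means that $\mathcal Af$ is an affine function of $s_{-\gamma}$. Splines therefore satisfy $\sup|\mathcal Af|\le C(b-a)^{-1/2}\|f\|$. Set
$$w_{a,b}(s)=a^{1/2}s+b^{-1/2}s^2.$$
Let $0\le2a\le b\le1$, and let $k$ be a spline on $[a,b]$ with $|k(s)|\le\Lambda s^{3/2}$ and $|k'(s)|\le\Lambda s^{1/2}$ at $s=a$ and $s=b$. Then
$$|k|\le C\Lambda w_{a,b},\qquad|k'|\le C\Lambda\sqrt b\qquad\text{on }[a,b]. \tag{3.4}$$
To see this, subtract the free flight having the same state at $a$, which is bounded by $C\Lambda a^{1/2}s$. The remainder has norm at most $C\Lambda$, by comparison with its cubic interpolant. Its image under $\mathcal A$ is thus bounded by $C\Lambda b^{-1/2}$, and (3.4) follows by integration.

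The process without force started from the zero state has position $Y(s)=\int_0^s\mathrm e^{-\gamma(s-r)}B_r\,\mathrm dr$. With $\bar B_s=\sup_{[0,s]}|B|$, for $s\le1$,
$$|Y'(s)|\le C\bar B_s,\qquad|Y(s)|\le Cs\bar B_s,\qquad\Big|Y(s)-\int_0^sB\Big|\le Cs^2\bar B_s. \tag{3.5}$$
On $[0,u]$, $Y$ is the sum of the spline with the same end states and an independent centered Gaussian path $R$. We call $R$, and its time translates, the *bridge* on the interval. Its Cameron–Martin space is $(H^2_0,\|\cdot\|)$. For a bridge on an interval of length $u\le1$, put $\xi(R)=u^{-1/2}\sup|R'|$. By (3.4) and (3.5), $\mathbb E\,\mathrm e^{c\xi(R)^2}\le C$.

Let $f_0$ be the spline from $x$ to $y$ and $Z$ the bridge on $[0,t]$. The unkilled density is $c_t\mathrm e^{-\mathcal E(f_0)}$ with $c_t\asymp t^{-2d}$, and
$$\mathbf M=c_t\,\mathrm e^{-\mathcal E(f_0)}\operatorname{Law}(f_0+Z). \tag{3.6}$$
If $[0,t]$ is cut into $n$ intervals, the orthogonal decomposition of $H^2_0$ gives $f_0+Z=g+\sum_iR_i$. Here $g$ is the piecewise spline with the same states at the nodes, the $R_i$ are the bridges on the intervals, and all these terms are independent. Moreover, $2\mathcal E(g)-2\mathcal E(f_0)$ is a $\chi^2$ variable with $2d(n-1)$ degrees of freedom.

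Time reversal preserves the law of $Z$ and replaces $(x,\gamma)$ by $(y^*,-\gamma)$. Also $H_t(y^*)=H_t(y)$. Every construction and statement made below near time $0$ is therefore understood to be made near time $t$ as well, by reversal.

### 3.2 Persistence of the bridge

**Lemma 3.3 (Oscillation under survival).** *Let $(A_u)_{0<u\le U}$ be a decreasing family of events adapted to the filtration of $B$, with $\mathbb P(A_u)\le\delta(U/u)^{1/4}$. Then, for all $r\ge0$,*
$$\mathbb P\big(A_U,\ \bar B_U\ge r\sqrt U\big)\le C\delta\,\mathrm e^{-cr^2}.$$

*Proof.* We may assume $r\ge1$. Let $u_j=2^{-j}U$ and
$$\zeta_j=2^{j/4}U^{-1/2}\sup_{s\in[u_{j+1},u_j]}|B_s-B_{u_{j+1}}|.$$
Then $\zeta_j$ is independent of the past at time $u_{j+1}$, and
$$\mathbb P(\zeta_j>z)\le C\mathrm e^{-c2^{j/2}z^2},\qquad\bar B_{u_j}\le7\sqrt U\sup_{i\ge j}\zeta_i. \tag{3.7}$$
The probability in the statement is therefore at most $\sum_j\mathbb P(A_{u_{j+1}})\,\mathbb P(\zeta_j>r/8)\le C\delta\mathrm e^{-cr^2}$. ∎

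**Lemma 3.4 (Persistence).** *Let $0<2a\le b\le1$ and $w=w_{a,b}$. Let $R$ be the bridge on $[a,b]$ and $\mathbf n$ a unit vector.*

*(a) For all $\Lambda\ge1$ and $r\ge0$,*
$$\mathbb P\Big(\mathbf n\cdot R\ge-\Lambda\big(w+\tfrac sb|R|+|R|^2\big)\text{ on }[a,b],\ \xi(R)\ge r\Big)\le C\Lambda(a/b)^{1/4}\mathrm e^{-cr^2}.$$

*(b) For some constant $C_0$,*
$$\mathbb P\big(\mathbf n\cdot R\ge-C_0w\text{ on }[a,b],\ \xi(R)\le C_0\big)\ge c(a/b)^{1/4}.$$

*Proof.* Use the time $v=s-a\in[0,U]$, where $U=b-a\asymp b$. Then $w\asymp a^{3/2}+a^{1/2}v+b^{-1/2}v^2$. Write $Y=R+k$ on $[0,U]$, with $k$ a spline independent of $R$, and put $B^1=\mathbf n\cdot B$.

**Step 1: proof of (b).** Apply Lemma 3.3 to the events in (2.1) with $\alpha=a$. For a large constant $r$, with probability at least $c(a/b)^{1/4}$ we have both $\int_0^vB^1\ge-a^{1/2}s$ on $[0,U]$ and $\bar B_U\le r\sqrt U$. On this event, (3.4) and (3.5) give $|k|+|Y-\int B|\le Cw$ and $\xi(R)\le C$. This proves (b).

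**Step 2: a quadratic barrier.** Let $A$ be the event in (2.1). By the Cameron–Martin formula and Lemma 3.3,
$$\mathbb P\Big(\alpha^{3/2}+\alpha^{1/2}v+u^{-1/2}v^2+\int_0^vB^1\ge0\text{ for all }v\le u\Big)=\mathbb E\big[\mathbb 1_A\,\mathrm e^{2B^1_u/\sqrt u-2}\big]\le C(\alpha/u)^{1/4}.$$
For $u\le U$, let $A'_u(\Lambda)$ be the event that $\int_0^vB^1\ge-\Lambda w$ for all $v\le u$. The last bound, used with $\alpha=C\Lambda^2a$ and with $u/(C\Lambda^2)$ in place of $u$, gives
$$\mathbb P(A'_u(\Lambda))\le C\Lambda(a/u)^{1/4}.$$

**Step 3: proof of (a).** By (3.4), the event that $|k|\le b^{-1/2}v^2$ and $|k'|\le\sqrt b$ on $[0,U]$ has probability at least $c$. It is independent of $R$, so we may intersect with it at the price of a constant. On the intersection, $\xi(R)\le C(1+\bar B_U/\sqrt U)$ and
$$\mathbf n\cdot Y\ge-C\Lambda\big(w+\tfrac sb|Y|+|Y|^2\big).$$
Let $A_u$ be the event that this last inequality holds on $[0,u]$. As long as $\bar B_v\le7\sqrt U$, (3.5) gives $\frac sb|Y|+|Y|^2+|Y-\int B|\le Cw$. Almost surely, only finitely many $\zeta_i$ exceed $1$. Considering the largest such index and using (3.7), we obtain
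$$A_{u_j}\subset A'_{u_j}(C\Lambda)\cup\bigcup_{i\ge j}\big(A'_{u_{i+1}}(C\Lambda)\cap\{\zeta_i>1\}\big).$$
By Step 2 and independence, $\mathbb P(A_u)\le C\Lambda(a/u)^{1/4}$ for all $u\le U$. Lemma 3.3 now gives (a). ∎

### 3.3 Decomposition of the time interval

We cut $(0,t)$ into *blocks*. These are the left blocks $[2^{-j-1}h,2^{-j}h]$ for $j\ge0$, their mirror images near $t$, and the middle blocks $[ih,(i+1)h]$ for $1\le i\le N-2$. On a left block $J$, one has $s\asymp|J|$.

Define two time scales:
$$\theta_x=\rho_0(x)^{2/3}\vee\rho_1(x)^2,\qquad T_x=\begin{cases}\min_{2\le j\le m}|\rho_j(x)|^{-2/(2j-3)}&\text{in case (i)},\\ |p|^{-4}&\text{in case (ii)}.\end{cases}$$
The value $T_x=\infty$ is allowed. Let $\theta$ be the smallest element of $2^{\mathbb Z}h$ with $\theta\ge\theta_x$. Let $T$ be the largest element of $2^{\mathbb Z}h$ with $T\le T_x\wedge2^{-N}h$.

If $T\ge2^{3N}\theta$, we call
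$$[a,b]=[2^N\theta,\,2^{-N}T]$$
the left *gap*, and we set $\pi_x=(a/b)^{1/4}$. Otherwise there is no left gap and $\pi_x=1$. The right gap and $\pi_y$ are defined by reversal.

Up to a factor $C\mathrm e^{L}$, $H_t(x)$ equals $1\wedge(\theta_x/(t\wedge T_x))^{1/4}$. Since $1\le(t\wedge T_x)/T\le N2^{N+1}$, it follows that
$$|\log H_t(x)-\log\pi_x|\le CN. \tag{3.8}$$
For a left block $J$, put $\lambda_J=\min_{s\in J}|\rho(\ell(s))|/s^{3/2}$.

**Lemma 3.5 (Free flight).** *If there is a left gap, then $|\rho(\ell)|\le Cw_{\theta,T}$ on $[\theta,T]$. In all cases, for every $r\ge0$, at most $C(N+r)$ left blocks outside the gap satisfy $\lambda_J\le2^{N+r}$.*

*Proof.* Consider case (i). Write $\rho_j=\rho_j(x)$ and $\Delta(s)=\max_{0\le j\le m}|\rho_j|s^j$. By finite type and compactness, $\max_{0\le j\le m}|\rho_j(q,v)|\ge c$ for $q\in\overline{\mathcal O}$ and $|v|=1$. Hence $\Delta(s)\ge c(|p|s)^m$ for $s\le h$, and Taylor's formula gives
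$$\Big|\rho(\ell(s))-\sum_{j=0}^m\rho_js_\gamma^j\Big|\le C(|p|s)^{m+1}\le\frac CK\Delta(s). \tag{3.9}$$

If there is a gap, then $\Delta(T)\le T^{3/2}$. For $s\in[\theta,T]$, the terms with $j\ge2$ and the remainder are then at most $C(s/T)^2T^{3/2}$. The terms with $j\le1$ are at most $C\theta^{1/2}s$. This proves the first assertion.

At most $CN$ left blocks outside the gap meet $[\theta_x,T_x]$, because $[\theta_x,T_x\wedge h]\subset[\theta/2,2^{N+1}T]$. We discard them. Two nonzero monomials $|\rho_i|s^i$ and $|\rho_j|s^j$ with $i\ne j$ are within a given constant factor of each other on only boundedly many blocks. We discard these blocks too, for a large value of that factor.

On the remaining blocks, one term dominates in (3.9), so $|\rho(\ell(s))|\ge c\Delta(s)$. Moreover,
$$\frac{\Delta(s)}{s^{3/2}}\ge\Big(\frac{\theta_x}s\Big)^{1/2}\quad\text{if }s\le\theta_x,\qquad\frac{\Delta(s)}{s^{3/2}}\ge\Big(\frac s{T_x}\Big)^{1/2}\quad\text{if }s\ge T_x.$$
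These lower bounds are geometric along the blocks, which gives the count.

In case (ii), expand to first order. The remainder is at most $C|p|^2s^2=CT_x^{-1/2}s^2$, which gives the first assertion. For the count, also discard the at most $CL$ blocks meeting $[T_x,h]$. On the others the remainder is at most $Cs^{3/2}$, and the same argument applies to the terms $j=0,1$. ∎

Among the blocks outside the gaps, we call *remote* the left and right blocks with $\lambda_J>2^N$. All the others, including the middle blocks, are *contact* blocks. By Lemma 3.5,
$$\#\{\text{contact blocks}\}\le CN,\qquad\sum_{J\text{ remote}}\lambda_J^{-1}\le CN2^{-N}. \tag{3.10}$$
If there is a left gap, all blocks in $[\theta,a]\cup[b,T]$ are contact blocks, since $w_{\theta,T}\le2s^{3/2}$ there.

Comparing $\ell$ with an almost optimal admissible path through (3.2) gives $\rho(\ell(s))\ge-CN^{3/2}s^{3/2}$. As $CN^{3/2}<2^N$, this determines the sign on remote blocks:
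$$\rho(\ell(s))\ge\lambda_Js^{3/2}\qquad\text{on every remote left block }J. \tag{3.11}$$

We shall modify paths in two ways.

**Lemma 3.6 (Flattening).** *Let $g$ join the state $x$ to the state $y$, with $\mathcal E(g)\le N^3$. There is a path $\hat g$ with the same end states such that*
$$\|\hat g\|\le\|g\|+C\sqrt N,\qquad\sup|\hat g-g|\le CN^{3/2}2^{-N}.$$
*If there is a left gap, then $\hat g=\ell$ on $[a,b]$ and $\rho(\hat g)\ge(\rho(g)\wedge0)-Cw_{\theta,T}$ on $[\theta,T]$. The same holds for a right gap, and $\hat g=g$ elsewhere.*

*Proof.* Suppose there is a left gap. Take a smooth function $\chi$ of $\log s$, with values in $[0,1]$, equal to $0$ on $[a,b]$ and to $1$ outside $[\theta,T]$. Each transition spans $N$ dyadic scales, so we can arrange that $|\chi^{(i)}(s)|\le C/(Ns^i)$ for $i=1,2$.

Put $k=g-\ell$ and $\hat g=\ell+\chi k$. Then $\mathcal A\hat g=\chi\mathcal Ag+2\chi'k'+(\mathcal A\chi)k$, and (3.2) gives $\|\hat g\|\le(1+C/N)\|g\|$. Since $\rho$ has bounded second derivatives,
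$$\rho(\hat g)\ge(1-\chi)\rho(\ell)+\chi\rho(g)-C|k|^2.$$
On $[\theta,T]$ we have $|k|^2\le CN^3s^3\le CT^{-1/2}s^2$, because $T\le2^{-N}$. The claims follow from Lemma 3.5, after repeating the construction at the right end. ∎

**Lemma 3.7 (Pushing).** *There is $\varepsilon_0>0$ with the following property. Let $g:[0,t]\to\{\rho\ge-\varepsilon_0\}$ oscillate by at most $\varepsilon_0$ on every time interval of length $h$. There is a smooth $\nu:[0,t]\to\mathbb R^d$, equal to $\nabla\rho(g(0))$ on $[0,h]$ and to $\nabla\rho(g(t))$ on $[t-h,t]$, such that every smooth $\eta:[0,t]\to[0,\varepsilon_0]$ satisfies*
$$\rho(g+\eta\nu)\ge(\rho(g)\wedge0)+c\eta,\qquad\|\eta\nu\|\le C[\eta],$$
*where $[\eta]^2=\sum_{i=0}^2h^{2i-4}\int_0^t|\eta^{(i)}|^2$.*

*Proof.* Take $\nu=\sum_{i=0}^N\vartheta_i\nabla\rho(g(ih))$, where $(\vartheta_i)$ is a smooth partition of unity at scale $h$. We choose $\vartheta_i$ supported within $2h$ of $ih$, with $\vartheta_0=1$ on $[0,h]$ and $\vartheta_N=1$ on $[t-h,t]$. Then $|\nu^{(i)}|\le Ch^{-i}$ for $i\le2$, which gives the norm bound. Also $|\nu-\nabla\rho(g)|\le C\varepsilon_0$.

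Fix $r_0>0$ such that $|\nabla\rho|\ge c$ on $\{|\rho|\le r_0\}$, and take $\varepsilon_0$ small. Where $|\rho(g)|\le r_0$, Taylor's formula gives $\rho(g+\eta\nu)\ge\rho(g)+c\eta$. Elsewhere, $\rho(g+\eta\nu)\ge r_0-C\eta\ge c\eta$. ∎

For each block $J$, fix a smooth $\chi_J\ge0$ equal to $1$ on $J$, supported within $|J|/4$ of $J$, with $|\chi_J^{(i)}|\le C|J|^{-i}$ for $i\le2$. The supports have bounded overlap. Hence any finite sum $\eta=\sum_J\kappa_J|J|^{3/2}\chi_J$ with $\kappa_J\geq0$ vanishes near $0$ and $t$ and satisfies
$$[\eta]+h^{-3/2}\sup\eta\le C\Big(\sum_J\kappa_J^2\Big)^{1/2}. \tag{3.12}$$

### 3.4 Upper-bound

*Proof of Proposition 3.1.* Cut each contact block into $M=\lceil N^{2/3}\rceil$ equal cells. Take each gap as one cell, and each connected component of the remaining set as one cell. By (3.10), this gives $n\le CN^{5/3}$ cells, each of length at most $h$.

Decompose $f=g+\sum_iR_i$ along these cells as in Section 3.1, and write $\xi_i=\xi(R_i)$. For a small constant $c_1$, define
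$$\mathcal G_E=\Big\{\mathcal E(g)<E,\quad c_1\sum_i\xi_i^2\le N^3\Big\}.$$

**Step 1: proof of (a).** Suppose there is a left gap, and let $R$ be its bridge. By (3.2) and (3.4), $|g-\ell|\le C\|g\|w_{a,b}$ on $[a,b]$. There we also have $|\rho(\ell)|\le Cw_{a,b}$ and $|\ell(s)-q|\le Cs/b$. Thus, if $f\in S$,
$$0<\rho(f)\le\nabla\rho(q)\cdot R+C(1+\|g\|)w_{a,b}+C\frac sb|R|+C|R|^2\qquad\text{on }[a,b].$$
Since $\rho(q)\le\theta^{3/2}$ is small, $|\nabla\rho(q)|\ge c$. Conditionally on $g$, Lemma 3.4(a) therefore applies with $\Lambda=C(1+\|g\|)$. By independence of the bridges, for $c_1$ small enough,
$$\mathbb E\Big[\mathbb 1_S\,\mathrm e^{c_1\sum\xi_i^2}\,\Big|\,g\Big]\le C^n(1+\|g\|)^2\pi_x\pi_y\le C^nN\,\mathrm e^{\mathcal E(g)/(2N)}\pi_x\pi_y.$$
Because $E\le N^3$,
$$\mathbb 1_{\mathcal G_E^c}\le\exp\Big(\big(1-\tfrac1N\big)(\mathcal E(g)-E)+c_1\sum_i\xi_i^2\Big).$$
The $\chi^2$ law gives
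$$\mathrm e^{-\mathcal E(f_0)}\,\mathbb E\,\mathrm e^{(1-\frac1{2N})\mathcal E(g)}\le(2N)^{d(n-1)}.$$
Combining these three bounds with (3.6), we obtain
$$\mathbf M(S\setminus\mathcal G_E)\le c_t\,\pi_x\pi_y\,(CN)^{dn}\,\mathrm e^{-E+E/N}.$$
Now $n\log N\le CN^2$ and $E/N\le N^2$, so (a) follows from (3.8).

**Step 2: the bound on $\omega$.** Let $f\in S\cap\mathcal G_E$. The cells have length at most $1/N$ and $\xi_i\le CN^{3/2}$. Hence $|f-g|\le C$ and $|f'-g'|\le CN$. In particular (3.3) applies to $g$, and $h\sup|g'|\le C/K$.

If $t\ge1/N$, then (3.3) gives $\omega(g)\le CN$. If $t<1/N$, then $\omega(g)\le\sqrt t\,\|g\|\le CN$. In both cases $\omega(f)\le CN$.

**Step 3: the bound on $I$.** We turn $g$ into an admissible path. For a contact block $J$, set $\kappa_J=1+M^{-3/2}\max\xi_i$, the maximum being over the cells of $J$. For a block in a gap, set $\kappa_J=(a/|J|)^{1/2}+(|J|/b)^{1/2}$. Then
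$$\sum_J\kappa_J^2\le CN+CM^{-3}N^3\le CN.$$
On a contact block, $|f-g|\le\kappa_J|J|^{3/2}$ and $\rho(f)>0$. By Lemmas 3.5 and 3.6, it follows that $\rho(\hat g)\ge-C\kappa_J|J|^{3/2}$ on all contact and gap blocks. On remote blocks, (3.2) and (3.11) give $\rho(\hat g)>0$.

Let $\eta$ be a large constant multiple of $\sum_J\kappa_J|J|^{3/2}\chi_J$. By (3.12), $[\eta]\le C\sqrt N$ and $\eta\le C/N$. For $K$ large, Lemma 3.7 applies to $\hat g$ and shows that $\hat g+\eta\nu$ is admissible. Therefore $\sqrt{2I}\le\sqrt{2E}+C\sqrt N$. Squaring and using $E\le N^3$ gives $I\le E+CN^2$. ∎

### 3.5 Lower-bound

*Proof of Proposition 3.2.* Here $N=N(0)$.

**Step 1: a reference path.** Take an admissible $f$ with $\mathcal E(f)\le I+1$, and let $\hat f$ be given by Lemma 3.6. Let $\eta$ be the sum of $|J|^{3/2}\chi_J$ over the contact blocks not adjacent to a gap, plus one further term for each gap. For the left gap this term is
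$$\chi_0(s)\Big(a^{1/2}s_\gamma+b^{-1/2}\int_0^sr_\gamma\,\mathrm dr\Big).$$
Here $\chi_0\geq0$ is smooth, equals $1$ on $[a/2,2b]$, vanishes outside $[a/4,4b]$, and satisfies $|\chi_0^{(i)}|\le Cs^{-i}$ for $i\le2$. This term has $[\,\cdot\,]$-norm at most $C$. Consequently:

- $[\eta]\le C\sqrt N$ and $\eta\le C/N$;
- $\eta\ge c|J|^{3/2}$ on every contact block $J$;
- on the left gap, $\eta$ is a spline and $\eta\asymp w_{a,b}$.

Put $f_1=\hat f+K_1\eta\nu$, with $\nu$ given by Lemma 3.7 for $\hat f$. The constant $K_1$ is chosen in Step 3 independently of $K$, and $K$ is then taken large enough for the lemma to apply. We obtain
$$\rho(f_1)\ge(cK_1-C)|J|^{3/2}\ \text{ on contact blocks},\qquad\rho(f_1)\ge(cK_1-C)w_{a,b}\ \text{ on the gap}. \tag{3.13}$$
Moreover, $\|f_1\|\le\sqrt{2I+2}+CK_1\sqrt N$. On the left gap, $f_1=\ell+K_1\eta\nabla\rho(q)$ is a spline.

**Step 2: a symmetric event.** Let $\mathcal T$ be the event that $Z$ satisfies the following conditions and their mirror images, with $C_2$ a large constant:

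- $|Z(s)|+s|Z'(s)|\le C_2s^{3/2}$ on each left contact block;
- $|Z(s)|+s|Z'(s)|\le\lambda_J^{1/2}s^{3/2}$ on each left remote block $J$;
- $|Z|\le C_2h^{3/2}$ on each middle block.

Each condition defines a symmetric convex set. Since $Y$ is the sum of $Z$ and an independent path, Anderson's inequality [1] shows that each condition is at least as likely for $Z$ as for $Y$.

By (3.5) and Chebyshev's inequality, a condition of the first kind has probability at least $1/2$, and one of the second kind has probability at least $1-C/\lambda_J$. For a middle block starting at $s_0$, the centered Gaussian vector $(h^{-3/2}Y(s_0),h^{-1/2}Y'(s_0))$ has variances at most $CN^3$. It therefore lies in the unit ball with probability at least $cN^{-3d}$. Given this, the third condition holds with probability at least $1/2$, by the Markov property and (3.5).

The Gaussian correlation inequality [16] states that closed symmetric convex sets are positively correlated under a centered Gaussian law. We apply it to finitely many times and pass to the limit. With (3.10), this gives
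$$\mathbb P(\mathcal T)\ge(cN^{-3d})^{CN}\prod_{J\text{ remote}}(1-C/\lambda_J)\ge\mathrm e^{-CN^2}.$$

**Step 3: survival.** Write $Z=Z^\circ+R_x+R_y$, where $Z^\circ$ is obtained by replacing $Z$ on each gap by the spline with the same end states. The three terms are independent, and $\mathcal T$ depends only on $Z^\circ$.

Let $A_x$ be the event of Lemma 3.4(b) for $R_x$, with $\mathbf n$ the direction of $\nabla\rho(q)$. If there is no left gap, let $R_x=0$ and let $A_x$ be the whole probability space. Define $A_y$ likewise. We claim that $f_1+Z\in S$ on $\mathcal T\cap A_x\cap A_y$.

On contact blocks, this follows from (3.13) when $K_1$ is large. On a remote left block, (3.2) and (3.11) give
$$\rho(f_1+Z)\ge\big(\lambda_J-C\|f_1\|-C\lambda_J^{1/2}\big)s^{3/2},$$
which is positive because $\lambda_J>2^N$.

It remains to consider the gap. The two blocks adjacent to it are contact blocks, so (3.4) gives $|Z^\circ|\le Cw_{a,b}$ on $[a,b]$. There we also have $|f_1-q|\le Cs/b$ and $|R_x|\le C_0\sqrt b\,s$. Hence
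$$\rho(f_1+Z)\ge\rho(f_1)-C|Z^\circ|+\nabla\rho(q)\cdot R_x-C\frac sb|R_x|-C|R_x|^2\ge(cK_1-C)w_{a,b}.$$
This is positive for $K_1$ large, which proves the claim.

**Step 4: the shift.** Let $X$ be the Wiener integral of $f_1-f_0\in H^2_0$ against $Z$. Since $f_1-f_0$ is a spline on each gap, $(X,Z^\circ)$ is independent of $(R_x,R_y)$. Also $\mathcal E(f_1)=\mathcal E(f_0)+\mathcal E(f_1-f_0)$. The Cameron–Martin formula and Step 3 give
$$\mathbf M(S)=c_t\mathrm e^{-\mathcal E(f_1)}\,\mathbb E\big[\mathbb 1_{f_1+Z\in S}\,\mathrm e^{-X}\big]\ge c_t\mathrm e^{-\mathcal E(f_1)}\,\mathbb E\big[\mathbb 1_{\mathcal T}\,\mathrm e^{-X}\big]\,\mathbb P(A_x)\,\mathbb P(A_y).$$
By symmetry, $\mathbb E[\mathbb 1_{\mathcal T}\mathrm e^{-X}]=\mathbb E[\mathbb 1_{\mathcal T}\cosh X]\ge\mathbb P(\mathcal T)$. Finally, $\mathcal E(f_1)\le I+CN^2$ and $\mathbb P(A_x)\mathbb P(A_y)\ge c\pi_x\pi_y$. We conclude with (3.8). ∎

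## 4. Two-sided estimates, eigenvectors and long-time asymptotics

From now on $K$ is fixed, and constants may depend on it.

### 4.1 Proof of Theorem 2.1 and Corollary 2.4

*Proof of Theorem 2.1.* The killed process does not depend on the values of $F$ outside $\overline{\mathcal O}$, so we take $F$ compactly supported. After an integration by parts, the Girsanov density with respect to the process without force is $\mathrm e^G$, where
$$G(f)=F(f(t))\cdot W_f(t)-\int_0^tW_f\cdot DF(f)f'\,\mathrm ds-\frac12\int_0^t|F(f)|^2\,\mathrm ds.$$
Thus $P(y):=\int_S\mathrm e^G\,\mathrm d\mathbf M$ equals $\mathrm p^D_t(x,y)$ for almost every $y$. We first prove (2.2) for $P$.

Write $N_0=N(0)$ and $\mathcal H=t^{-2d}H_t(x)H_t(y)$. On $S$ we have $|f'|\le|p|+\omega(f)+C$. Since $t|p|\le CN_0$, it follows that
$$|G|\le C(N_0^2+\omega^2)\qquad\text{on }S. \tag{4.1}$$
Note also that $N(E)^2\le C(N_0^2+E^{2/3})$.

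**Upper-bound.** By Proposition 3.1(a), $\mathbf M(S\setminus\mathcal G_E)\to0$ as $E\to\infty$. The sets $(S\cap\mathcal G_E)\setminus\mathcal G_{E-1}$, for $E=1,2,\dots$, therefore cover $S$ up to a null set. Proposition 3.1 and (4.1) yield
$$P(y)\le\mathcal H\sum_{E\ge1:\ I\le E+CN(E)^2}\mathrm e^{-E+CN(E)^2}\le\mathcal H\,\mathrm e^{-I+CN_0^2}.$$
For the last inequality, the terms with $E\le2I$ satisfy $N(E)\le CN_0$ and $E\ge I-CN_0^2$. For the other terms, use $CE^{2/3}\le E/2+C'$.

**Lower-bound.** Take $E=C_3N_0^3$ with $C_3$ a large constant. Propositions 3.1(a) and 3.2 give $\mathbf M(S\setminus\mathcal G_E)\le\mathbf M(S)/2$. On $S\cap\mathcal G_E$, Proposition 3.1(b) and (4.1) give $|G|\le CN_0^2$. Hence $P(y)\ge\mathcal H\,\mathrm e^{-I-CN_0^2}$.

As $N_0^2\le C(1+I^{2/3}+L^2)$, this proves (2.2) for $P$.

**Passage to every $y$.** Choose $y_n\to y$ with $P(y_n)=\mathrm p^D_t(x,y_n)$. In the $C^1$ topology, $S$ is open and $G$ is continuous. By (3.6) and Fatou's lemma, $P(y)\le\mathrm p^D_t(x,y)$, which transfers the lower-bound. By weak compactness in $H^2$, the function $I_t(x,\cdot)$ is lower semicontinuous, while $H_t$ and $L$ are continuous. The upper-bound at $y_n$ therefore passes to the limit, with a larger constant. ∎

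*Proof of Corollary 2.4.* Write $I_0=I_t(x)$ and $\varepsilon=(1+I_0)^{-1/3}$. Since $I=I_t(x,y)\ge I_0\vee\mathcal E(f_0)$,
$$-I+CI^{2/3}\le-(1-\varepsilon)I_0-\tfrac\varepsilon2\mathcal E(f_0)+C'\varepsilon^{-2}.$$
Moreover $\int c_t\mathrm e^{-\varepsilon\mathcal E(f_0)/2}\,\mathrm dy=(2/\varepsilon)^d$. Integrating (2.2) in $y$ gives the upper-bound.

For the lower-bound, take $f$ starting from $x$ and staying in $\overline{\mathcal O}$, with $\mathcal E(f)\le I_0+1$. Let $h=t/\lceil K/\varepsilon\rceil$. By (3.3), the construction of Lemma 3.7 applies to $f$ with this $h$. Choose $\eta$ equal to $h^{3/2}$ on $[t-h,t]$ and to $0$ before $t-2h$, with $[\eta]\le C$. Then $\rho(f+\eta\nu)\ge ch^{3/2}$ on $[t-h,t]$.

By adding a spline on $[t-h,t]$, we can move the final position by up to $c'h^{3/2}$ and the final velocity by up to $c'h^{1/2}$, while keeping half of this margin. The norm increases by at most $C$. We obtain a set of states $y$ of volume at least $ch^{2d}$ on which
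$$I_t(x,y)\le I_0+C(1+I_0)^{1/2},\qquad H_t(y)\ge c(h/t)^{1/4}.$$
Integrating (2.2) over this set gives the lower-bound. ∎

### 4.2 Eigenvector estimates

For every $u>0$, Taylor's formula gives $u|p|\le\operatorname{diam}\mathcal O+C\sqrt{V(x)}\,u^{3/2}$. Hence $V(x)\ge c|p|^3$.

**Lemma 4.1 (Action and braking cost).** *Let $t\in(0,1]$, $x,y\in D$ and $\mathcal V=V(x)+V(y^*)$. Then*
$$|I_t(x,y)-\mathcal V|\le C\big(t^{-3}+t^{-1}\mathcal V^{2/3}\big).$$

*Proof.* Let $f$ be a path on $[0,t]$ with $|f'|\le v$. Expanding the square shows that $\int|\mathcal Af|^2$ and $\int|f''|^2$ differ by at most $Cv^2$.

Choose a smooth $\beta$ on $[0,t/3]$ with $\beta(0)=0$, $\beta'(0)=1$, $0\le\beta'\le1$ and $\beta'=0$ near $t/3$, such that $|\beta''|\le C/t$ and $|\beta'''|\le C/t^2$. The path $f\circ\beta$ has the same initial state as $f$, stays in the range of $f$, and comes to rest. Furthermore,
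$$|(f\circ\beta)''|^2=\beta'^4|f''\circ\beta|^2+\beta'\beta''\big(|f'\circ\beta|^2\big)'+\beta''^2|f'\circ\beta|^2.$$
Integrating the middle term by parts gives
$$\int_0^{t/3}|(f\circ\beta)''|^2\le\int_0^{t/3}|f''|^2+Cv^2/t.$$

Apply this at both ends of an almost optimal admissible path, and use (3.3). We get $\mathcal V\le I+C(t^{-3}+t^{-1}I^{2/3})$, where $I=I_t(x,y)$. This proves the lemma when $I\le\mathcal V$.

Conversely, apply it to almost optimal paths for $V(x)$ and $V(y^*)$. By (3.3) with $\gamma=0$, their speed on $[0,1]$ is at most $C(1+\mathcal V)^{1/3}$. Use the resulting paths on the first third of $[0,t]$ and, reversed, on the last third. Since $\mathcal O$ is bounded, connected and $C^2$, the two rest points are joined in $\overline{\mathcal O}$ by a polygonal line with a bounded number of segments. Following each segment from rest to rest during the middle third costs at most $Ct^{-3}$. Hence $I\le\mathcal V+C(t^{-3}+t^{-1}\mathcal V^{2/3})$. ∎

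*Proof of Theorem 2.5.* In case (ii), $H\le H_t\le t^{-1/4}H$ and $L^2\le C(1+\mathcal V^{2/3})$. Theorem 2.1 and Lemma 4.1 therefore give, for $t\le1$,
$$\left|\log\frac{\mathrm p^D_t(x,y)}{H(x)H(y)}+V(x)+V(y^*)\right|\le\frac C{t^3}+\frac Ct\big(V(x)^{2/3}+V(y^*)^{2/3}\big). \tag{4.2}$$
Insert this bound with $t=1$ into $\phi(x)=\mathrm e^{\lambda_0}\int\mathrm p^D_1(x,y)\phi(y)\,\mathrm dy$. The variables separate, and the integrals in $y$ are positive finite constants. This gives the estimate for $\phi$. The equation for $\psi$ gives the other estimate in the same way. ∎

### 4.3 Long-time asymptotics

*Proof of Theorem 2.6.* Let $\Pi(\mathrm dz)=\phi(z)\psi(z)\,\mathrm dz$. With respect to this probability measure, the kernels $\mathrm r_t$ satisfy the Chapman–Kolmogorov relation and have integral one in each variable. By (4.2), Theorem 2.5 and Young's inequality, for $t\le1$,
$$|\log\mathrm r_t(x,y)|\le\frac C{t^3}+\frac{V(x)+V(y^*)}{32},\qquad\int\mathrm e^{\frac34(V(z)+V(z^*))}\,\Pi(\mathrm dz)<\infty. \tag{4.3}$$

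**Step 1: a uniform moment.** Let $Q_tu(x)=\int\mathrm r_t(x,z)u(z)\,\Pi(\mathrm dz)$ and $\Psi=\mathrm e^{V/2}$. By (4.3), $Q_t\Psi\le\mathrm e^{C/t^3}\Psi^{1/16}$. With this value of $C$, Jensen's inequality gives
$$Q_t\Psi=Q_{t/2}Q_{t/2}\Psi\le\mathrm e^{8C/t^3}(Q_{t/2}\Psi)^{1/16}.$$
After $j$ iterations,
$$\log Q_t\Psi(x)\le\frac{8C}{t^3}\sum_{i<j}2^{-i}+16^{-j}\Big(\frac{8^jC}{t^3}+\frac{V(x)}{32}\Big).$$
Letting $j\to\infty$ gives $\sup_DQ_t\Psi\le\mathrm e^{16C/t^3}$. The same argument applies to the transposed kernels and the function $\mathrm e^{V(z^*)/2}$.

**Step 2: the product estimate.** The number $\mathrm r_{3t}(x,y)$ is the mean of $\mathrm r_t(z,z')$ under the probability measure
$$\mathrm r_t(x,z)\,\mathrm r_t(z',y)\,\Pi(\mathrm dz)\,\Pi(\mathrm dz').$$
By Step 1, the mean of $\mathrm e^{(V(z)+V(z'^*))/2}$ under this measure is at most $\mathrm e^{C/t^3}$. By (4.3), the means of $\mathrm r_t$ and of $1/\mathrm r_t$ are then both at most $\mathrm e^{C/t^3}$. Jensen's inequality yields $\mathrm e^{-C/t^3}\le\mathrm r_{3t}\le\mathrm e^{C/t^3}$.

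**Step 3: long times.** Since $\mathrm r_1\ge c$ and $\Pi$ is invariant, Doeblin's theorem gives $\sup_x\|\mathrm r_s(x,\cdot)-1\|_{L^1(\Pi)}\le C\mathrm e^{-\alpha s}$ for some $\alpha>0$ and all $s>0$. Since $\mathrm r_1\le C$,
$$|\mathrm r_{s+1}(x,y)-1|=\Big|\int\big(\mathrm r_s(x,z)-1\big)\mathrm r_1(z,y)\,\Pi(\mathrm dz)\Big|\le C\mathrm e^{-\alpha s}.$$

**Step 4: optimality.** Fix $x=(q,0)$ and $y=(q',0)$ with $q\ne q'$. By (3.2), $I_t(x,y)\ge c/t^3$. Theorem 2.1 then gives $\mathrm r_t(x,y)\le\mathrm e^{-c/t^3}$ for small $t$.

Next take $x=(q,v/t)$ with $v\ne0$ fixed and small. Its free flight stays in a fixed compact subset of $\mathcal O$ up to time $t$. Let $y$ be the final state of this flight, so that $I_t(x,y)=0$. Theorem 2.1 gives $\mathrm p^D_t(x,y)\ge\mathrm e^{-C\log^2(2/t)}$, whereas Theorem 2.5 gives $\phi(x)\psi(y)\le C\mathrm e^{-c/t^3}$. Hence $\mathrm r_t(x,y)\ge\mathrm e^{c/t^3}$ for small $t$. ∎
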